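\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathbf e}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Irrational rotation HT factors]{Unique decomposition and classification of the irrational rotation HT factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_\theta(\Gamma)=R_\theta\rtimes\Gamma$, where $R_\theta$ is the irrational rotation factor and $\Gamma$ is any non-amenable subgroup of $SL(2,\Z)$, possibly with torsion. We show that, up to unitary conjugacy, an isomorphism between two such factors preserves the cores and even the canonical generators. For $0<\eta,\theta<1/2$ we get that $M_\eta(\Gamma_1)\simeq M_\theta(\Gamma_2)$ iff $\eta=\theta$ and $\Gamma_1,\Gamma_2$ are conjugate in $SL(2,\Z)$, which proves a conjecture of Popa. We also classify these factors up to stable and virtual isomorphism, and compute their outer automorphism groups and fundamental groups. The fundamental group is non-trivial exactly when $\theta$ is quadratic.
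\end{abstract}

\maketitle

Write $\e(s)=e^{2\pi is}$ and $v\wedge w=v_1w_2-v_2w_1$. For irrational $\theta$, let $R_\theta$ be the hyperfinite II$_1$ factor, generated by unitaries $U_v$, $v\in\Z^2$, with
\[
U_vU_w=\e(\theta\,v\wedge w/2)\,U_{v+w},\qquad \tau(U_v)=0\quad(v\ne0).
\]
It carries an action $\sigma$ of $SL(2,\Z)$ and a \emph{gauge action} $\beta$ of $\R^2$:
\[
\sigma_g(U_v)=U_{gv},\qquad \beta_x(U_v)=\e(x\wedge v)U_v,\qquad \sigma_g\beta_x\sigma_g^{-1}=\beta_{gx}.
\]
One has $\Ad U_k=\beta_{\theta k}$, and
\begin{equation}\label{inner}
\beta_x\sigma_g\text{ is inner}\iff g=I\text{ and }x\in\Lambda_\theta:=(\Z+\theta\Z)^2 .
\end{equation}
Indeed, if $\sum b_kU_k$ implements $\beta_x\sigma_g$, then $k\mapsto|b_k|$ is invariant under translation by $(g-I)\Z^2$. So $g=I$, and then $x\in\theta k+\Z^2$ whenever $b_k\neq0$.

For non-amenable $\Gamma\subset SL(2,\Z)$ put $M_\theta(\Gamma)=R_\theta\rtimes_\sigma\Gamma$, with canonical unitaries $u_g$. These are Popa's \emph{irrational rotation HT factors}. The \emph{core} $R_\theta$ is an irreducible subfactor. It is HT, meaning that it is rigid in $M_\theta(\Gamma)$ and that $M_\theta(\Gamma)$ has property H relative to it (6.9.1 in \cite{P1}).

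The main theorem of \cite{P2} says that two torsion free HT cores of a II$_1$ factor are unitarily conjugate. For torsion free $\Gamma$, the factor $M_\theta(\Gamma)$ therefore remembers the abstract group $\Gamma$ and the cocycle conjugacy class of its action. The conjugacy argument was later extended to ICC groups (8.4 in \cite{IPP}) and to groups without finite normal subgroups (see \cite{I}). This excludes all $\Gamma$ containing $-I$, and it does not decide when two of the actions are cocycle conjugate.

Popa conjectured that for fixed $\Gamma$ the factors $M_\theta(\Gamma)$, $0<\theta<1/2$, are pairwise non-isomorphic (\cite{P1}; see the introduction of \cite{NPS}). Nicoara, Popa and Sasyk \cite{NPS} proved that each isomorphism class contains at most countably many of them. For $\Gamma$ with a parabolic element they also showed that the actions are pairwise non-conjugate, leaving cocycle conjugacy open. We know of no earlier result that separates the factors of two given irrational angles.

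In this paper we strengthen the theorem of \cite{P2} for these factors in two ways. We remove the hypothesis on torsion, and we show that the gauge action is determined along with the core. This leads to a complete classification.

We use the language of bimodules. For II$_1$ factors $A,B$, an $A$--$B$ bimodule of right dimension $0<t<\infty$ amounts to a unital embedding $A\to B^t$, up to unitary conjugacy. It is \emph{bifinite} if its left dimension is finite too. It is \emph{invertible} if the embedding is onto, that is, if the left dimension is $1/t$. The factors are \emph{virtually isomorphic} if a non-zero bifinite $A$--$B$ bimodule exists.

\begin{definition}
Let $\cH$ be an $R_\eta$--$R_\theta$ bimodule. A unitary $Y$ on $\cH$ \emph{implements} a pair of automorphisms $(\alpha,\alpha')$ if $Y(a\xi b)=\alpha(a)Y(\xi)\alpha'(b)$. We denote by $\Sigma(\cH)$ the group of all $(g,h)\in SL(2,\Z)^2$ for which $(\sigma_g,\sigma_h)$ is implemented. A real $2\times2$ matrix $L$ is a \emph{slope} of $\cH$ if there are $\kappa\in\R$ and a strongly continuous family of unitaries $W_x$, $x\in\R^2$, such that $W_x$ implements $(\beta_{Lx},\beta_x)$ and
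\[
W_xW_y=\e(\kappa\,x\wedge y/2)W_{x+y}.
\]
\end{definition}

Such a family is an integrated form of the constant curvature connections of \cite{CR}. Slopes multiply under relative tensor products. If $\cH$ has an invertible slope $L$, then the conjugate bimodule $\overline\cH$ has slope $L^{-1}$.

\begin{example}
Let $\operatorname{sg}(v)=1$ for $v\in2\Z^2$ and $\operatorname{sg}(v)=-1$ otherwise. Then $\operatorname{sg}(v)\operatorname{sg}(w)\operatorname{sg}(v+w)=(-1)^{v\wedge w}$. So $U_v\mapsto\operatorname{sg}(v)U_v$ is an isomorphism $R_{\theta+1}\to R_\theta$, and it commutes with $\sigma$ and $\beta$.
\end{example}

\begin{example}
For an integer matrix $C$ with $\det C\ne0$, put $C^\sharp=(\det C)C^{-1}$, so that $x\wedge C^\sharp v=Cx\wedge v$. Then $U_v\mapsto U_{C^\sharp v}$ embeds $R_{\theta\det C}$ into $R_\theta$ with index $|\det C|$. The associated bimodule has slope $C$, and its group $\Sigma$ contains $(g,h)$ whenever $g=ChC^{-1}$.
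\end{example}

\begin{example}
Let $\eta=-1/\theta$, and let $Z_x$, $x\in\R^2$, be the irreducible Weyl system on $L^2(\R)$ with $Z_xZ_y=\e(\eta\,x\wedge y/2)Z_{x+y}$. The formula $U_v\xi U_k=Z_vZ_{\theta k}\xi$ makes $L^2(\R)$ an invertible $R_\eta$--$R_\theta$ bimodule of right dimension $|\theta|$ (Rieffel \cite{R}). Taking $W_x=Z_{-x}$ shows that it has slope $\theta^{-1}I$. By the Stone--von Neumann theorem, for each $g\in SL(2,\Z)$ some unitary conjugates every $Z_x$ to $Z_{gx}$. Hence $(g,g)\in\Sigma$. These metaplectic operators were used in \cite{BCHL} to obtain Morita equivalences of C$^*$-crossed products by cyclic groups.
\end{example}

For $\Bbbk=\Z$ or $\Q$, and $S=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, put
\begin{gather*}
\Delta(\Bbbk)=\{(S,C)\in GL(2,\Bbbk)^2:\det S=\det C\},\\
S\theta=\frac{a\theta+b}{c\theta+d},\qquad j(S,\theta)=c\theta+d .
\end{gather*}
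The invertible bimodules in the three examples correspond to the generators
\[
\left(\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right),I\right),\qquad (\diag(\det C,1),C),\qquad \left(\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right),I\right)
\]
of $\Delta(\Z)$. Also $j(SS',\theta)=j(S,S'\theta)j(S',\theta)$. Write $(S,C)\in\Delta(\Z)$ as a word in these generators and their inverses, and form the corresponding tensor product. The result is an invertible bimodule $\cH(S,C)$, or equivalently an isomorphism
\[
\Phi_{S,C}:R_{S\theta}\to R_\theta^{|j(S,\theta)|}.
\]
It has slope $C/j(S,\theta)$, and $(ChC^{-1},h)\in\Sigma(\cH(S,C))$ for all $h\in SL(2,\Z)$. We fix one word for each pair. When $S$ has bottom row $(0,1)$ we use only Examples 1 and 2, so that $\Phi_{S,C}(U_v)=\pm U_{C^\sharp v}$.

Our main result is that these constructions account for all isomorphisms.

\begin{theorem}
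Let $\eta,\theta$ be irrational and let $\Gamma_1,\Gamma_2\subset SL(2,\Z)$ be non-amenable. Put $M_1=M_\eta(\Gamma_1)$ and $M_2=M_\theta(\Gamma_2)$.

$1^\circ$. $M_1\simeq M_2^t$ iff there is $(S,C)\in\Delta(\Z)$ with
\[
\eta=S\theta,\qquad t=|j(S,\theta)|,\qquad \Gamma_1=C\Gamma_2C^{-1}.
\]

$2^\circ$. After composition with an inner automorphism, any isomorphism $\Theta:M_1\to M_2^t$ maps $R_\eta$ onto $R_\theta^t$ and restricts to $\Phi_{S,C}\circ\beta_y$, for some $y\in\R^2$ and some $(S,C)$ as in $1^\circ$. If $t=1$, one can arrange that $\Theta$ maps the group $\T\{U_vu_g\}$ of $M_1$ onto that of $M_2$.

$3^\circ$. $M_1$ and $M_2$ are virtually isomorphic iff there is $(S,C)\in\Delta(\Q)$ such that $\eta=S\theta$ and $\Gamma_1\cap C\Gamma_2C^{-1}$ has finite index in both $\Gamma_1$ and $C\Gamma_2C^{-1}$.
\end{theorem}

If $t=1$, then $c=0$ and $\eta\equiv(\det C)\theta$ modulo $\Z$. So the Theorem contains Popa's conjecture:

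\begin{corollary}
For irrational $\eta,\theta\in(0,1/2)$, one has $M_\eta(\Gamma_1)\simeq M_\theta(\Gamma_2)$ iff $\eta=\theta$ and $\Gamma_1,\Gamma_2$ are conjugate in $SL(2,\Z)$. When $\Gamma_1=\Gamma_2=SL(2,\Z)$, the factors are stably isomorphic iff $\eta\in GL(2,\Z)\theta$, and virtually isomorphic iff $\eta\in GL(2,\Q)\theta$.
\end{corollary}

The next corollary computes the two invariants whose calculation was left open in (Remark $2^\circ$ of \cite{P2}). Let $\mathcal U_\theta$ be the group of $t>0$ with $t(\Z+\theta\Z)=\Z+\theta\Z$. Let $\mathcal U_\theta^1$ be the subgroup of those $t$ that act on $\Z+\theta\Z$ with determinant $1$. Let $\mathcal N(\Gamma)$ be the normalizer of $\Gamma$ in $SL(2,\Z)$, and $F_\Gamma$ the finite group of fixed points of $\Gamma$ in $\Q^2/\Z^2$.

\begin{corollary}
Let $M=M_\theta(\Gamma)$.

$1^\circ$. The fundamental group $\mathcal F(M)$ equals $\mathcal U_\theta$ if $\Gamma$ is normalized by an integer matrix of determinant $-1$, and $\mathcal U_\theta^1$ otherwise. Thus it is infinite cyclic if $\theta$ is quadratic, and trivial if not.

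$2^\circ$. There is an exact sequence
\[
1\to\operatorname{Hom}(\Gamma,\T)\to\Out(M)\to(F_\Gamma\times F_\Gamma)\rtimes(\mathcal N(\Gamma)/\Gamma)\to1 .
\]
In particular, $\Out(M_\theta(SL(2,\Z)))\simeq\Z/12\Z$.
\end{corollary}

For instance, $M_{\sqrt2}(SL(2,\Z))$ has fundamental group $(1+\sqrt2)^\Z$. The first part of Corollary 1 was predicted in \cite{NPS}, with conjugacy in $GL(2,\Z)$ instead of $SL(2,\Z)$. It was also predicted there that distinct angles give factors that are not even stably isomorphic, and that all the fundamental groups are trivial. These last two predictions fail for every $\Gamma$.

\medskip

The main step is to show that equivariance forces the existence of a slope. This takes Lemmas 1--4, in which we assume:

\smallskip
$(*)$ \emph{$\cH$ is an irreducible $R_\eta$--$R_\theta$ bimodule of finite right dimension, and $G\subset\Sigma(\cH)$ is a free group of rank two on which both coordinate projections are injective.}
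\smallskip

Write $\cH=p(L^2R_\theta)^m$, with $p$ a projection in $\cB=M_m(\mathbb C)\otimes R_\theta$. Put $N=p\cB p$ and let $\pi:R_\eta\to N$ be the left action, so $\pi(R_\eta)'\cap N=\mathbb Cp$. Put $\pi_v=\pi(U_v)$. We let $\sigma,\beta$ act entrywise, and normalize the trace of $\cB$ by $\tau(p)=1$.

For $\gamma=(g,h)\in\Sigma(\cH)$, an implementing unitary has the form $\xi\mapsto w_\gamma\sigma_h(\xi)$, where $w_\gamma\in\cB$ is a partial isometry from $\sigma_h(p)$ to $p$ and
\begin{equation}\label{equiv}
w_\gamma\sigma_h(\pi_v)w_\gamma^*=\pi_{gv}.
\end{equation}
Since $w_\gamma$ is unique up to a scalar, $\rho_\gamma=\Ad w_\gamma\circ\sigma_h$ defines an action on $N$. We have no regularity information on the $w_\gamma$. We therefore pass to infinitesimal gauge automorphisms, which fix them.

Let $\omega$ be a free ultrafilter on $\mathbb N$, and put $P=N^\omega=p\cB^\omega p$ and $P_0=\pi(R_\eta)'\cap P$. Let $V$ be the group of all sequences in $\Z^2$, and $X$ the group of sequences in $\R^2$ that tend to $0$ along $\omega$. Sequences that agree on a set in $\omega$ are identified. An element $\gamma=(g,h)\in G$ acts on $V$ by $g$ and on $X$ by $h$.

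Each $v\in V$ gives a unitary $\pi_v=(\pi_{v_n})_n\in P$, and $v\mapsto\pi_v$ is a projective representation. Each $x\in X$ gives an automorphism $\beta_x=(\beta_{x_n})_n$ of $\cB^\omega$. It fixes $\cB$ pointwise, so it preserves $P$. On $P$ we have the exact relations
\[
\rho_\gamma(\pi_v)=\pi_{\gamma v},\qquad \rho_\gamma\beta_x=\beta_{\gamma x}\rho_\gamma .
\]
For $x\in X$ and $v\in V$ define
\[
z(x,v)=\beta_x(\pi_v)\pi_v^*,\qquad K(x,v)=|\tau(z(x,v))|^2,\qquad \delta=(1-K)^{1/2}.
\]
For $k\in\Z^2$, the automorphism $\Ad\pi_k$ commutes with $\beta_x$ and multiplies $\pi_v$ by a scalar. Hence $z(x,v)$ is a unitary of $P_0$. It is scalar iff $K(x,v)=1$. We have $\rho_\gamma(z(x,v))=z(\gamma x,\gamma v)$ and
\begin{equation}\label{cocycle}
\begin{aligned}
z(x+x',v)&=\beta_x(z(x',v))\,z(x,v),\\
z(x,v+v')&=z(x,v)\,\pi_vz(x,v')\pi_v^* .
\end{aligned}
\end{equation}
As a function of $x$, $\tau(z(x,v))$ is a coefficient of $\beta$. As a function of $v$, it is a coefficient of the unitary representation $\xi\mapsto\beta_x(\pi_v)\xi\pi_v^*$. So $K$ is $G$-invariant and positive definite in each variable. Consequently $\delta$ is even and subadditive in each variable.

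We use Furstenberg's lemma \cite{F} in the following form: a non-amenable subgroup of $SL(2,\Z)$ preserves no probability measure on the real projective line $\mathbb P^1$. In particular, its orbits on $\mathbb P^1$ are infinite. The idea of viewing $\mathbb P^1$ as a boundary of $\Z^2$ on which translations act trivially, used in the next proof, comes from \cite{O}.

\begin{lemma}\label{mixing}
If $G_0\subset G$ is a non-amenable subgroup, then every finite dimensional $\rho(G_0)$-invariant subspace of $L^2(P_0)$ consists of scalars.
\end{lemma}

\begin{proof}
Identify $L^2(\cB)$ with $M_m(\mathbb C)\otimes\ell^2(\Z^2)$. For $f\in C(\mathbb P^1)$, let $T_f$ multiply the $k$-th Fourier coefficient by $f(\R k)$ if $k\ne0$, and by $0$ if $k=0$. The space $\mathcal K=L^2(\cB^\omega)\ominus L^2(\cB)$ is densely spanned by bounded sequences in $\cB$ that tend weakly to $0$ along $\omega$. The formula
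\[
\langle\Psi(f)\xi,\xi'\rangle=\lim_\omega\langle T_f\xi_n,\xi_n'\rangle
\]
defines a unital positive map $\Psi:C(\mathbb P^1)\to B(\mathcal K)$.

For fixed $l$ we have $f(\R(k+l))-f(\R k)\to0$ as $k\to\infty$. So $T_f$ commutes modulo compact operators with left and right multiplication by $U_l$. It also commutes with multiplication by scalar matrices. Hence $\Psi(f)$ commutes with these multiplications. The two actions of $\cB$ on $\mathcal K$ are normal, so $\Psi(f)$ is $\cB$-bimodular. Since $\sigma_hT_f\sigma_h^{-1}=T_{f\circ h^{-1}}$, we get
\[
\rho_\gamma\Psi(f)\rho_\gamma^{-1}=\Psi(f\circ h^{-1})\quad\text{on }p\mathcal Kp,\qquad\gamma=(g,h).
\]

Now $E_\cB(P_0)\subset\pi(R_\eta)'\cap N=\mathbb Cp$, so $L^2(P_0)\ominus\mathbb Cp\subset p\mathcal Kp$. Suppose this space has a non-zero $G_0$-invariant subspace with a finite orthonormal basis $(\xi_i)$. Then $f\mapsto\sum_i\langle\Psi(f)\xi_i,\xi_i\rangle$ is a non-zero finite measure on $\mathbb P^1$, invariant under the second projection of $G_0$. This contradicts Furstenberg's lemma.
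\end{proof}

The next lemma turns an estimate into an identity. Its proof starts with the averaging argument in the basic construction that underlies Popa's intertwining technique (cf. Lemma 2 in \cite{P2}).

\begin{lemma}\label{gap}
Let $X'\subset X$ and $V'\subset V$ be $G$-invariant subgroups. If $c:=\inf_{X'\times V'}K>1/2$, then $K=1$ on $X'\times V'$.
\end{lemma}

\begin{proof}
Let $\tilde P=P\,\overline\otimes\,\overline P$, where $\overline P$ is the conjugate algebra. Put $\tilde\pi_v=\pi_v\otimes\overline{\pi_v}$ and $\tilde\beta_x=\beta_x\otimes\overline{\beta_x}$. Then $K(x,v)=\langle\tilde\beta_x(\tilde\pi_v),\tilde\pi_v\rangle$. Let $Q\subset\tilde P$ be the fixed point algebra of $\tilde\beta(X')$. We must show that $\tilde\pi_v\in Q$ for $v\in V'$. As $E_Q(\tilde\pi_v)$ lies in the closed convex hull of the $X'$-orbit of $\tilde\pi_v$, we know that $\|E_Q(\tilde\pi_v)\|_2^2\ge c$.

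Let $\mathcal G$ be the group of automorphisms of $\tilde P$ generated by the $\rho_\gamma\otimes\overline{\rho_\gamma}$, $\gamma\in G$, and the $\Ad(\pi_k\otimes\overline{\pi_l})$, $k,l\in\Z^2$. It preserves $Q$ and the set $\T\tilde\pi(V')$. A $\mathcal G$-invariant vector in $L^2(\tilde P)$ lies in $L^2(P_0)\otimes\overline{L^2(P_0)}$, so it is a Hilbert--Schmidt operator on $L^2(P_0)$ commuting with $\rho(G)$. By Lemma \ref{mixing} it is a multiple of the vector $\hat1$. Thus $\mathcal G$ acts ergodically on $\tilde P$.

In the basic construction $\langle\tilde P,e_Q\rangle$, let $T$ be the element of minimal $\|\cdot\|_{2,\Tr}$ in the weakly closed convex hull of $\{\tilde\pi_ve_Q\tilde\pi_v^*:v\in V'\}$. Then $T\geq0$, $\Tr(T)\le1$ and $\langle T\hat1,\hat1\rangle\ge c$. By uniqueness, $T$ commutes with $\tilde\pi(V')$ and with $\mathcal G$. Ergodicity gives $T\hat1=\lambda\hat1$ with $\lambda\ge c$. Since $T$ also commutes with the right action of $Q$, it equals $\lambda$ on the right $Q$-module
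\[
\mathcal L=\overline{\operatorname{span}}\ \tilde\pi(V')Q\ \supset\ L^2(Q).
\]
So the projection onto $\mathcal L$ has trace at most $1/\lambda<2$, and the projection onto $\mathcal L_0=\mathcal L\ominus L^2(Q)$ has trace less than $1$.

Write $\mathcal L_0\simeq\bigoplus_iq_iL^2(Q)$, with projections $q_i\in Q$ and $\sum_i\tau(q_i)<1$. Let $\xi_i\in L^2(\tilde P)$ be the vector corresponding to $q_i$. Since $\xi_i=\xi_iq_i$, its left support has trace at most $\tau(q_i)$. The supremum $r$ of these left supports therefore has trace less than $1$. But $r$ is the smallest projection of $\tilde P$ that acts as the identity on $\mathcal L_0$ from the left, and $\mathcal L_0$ is $\mathcal G$-invariant. So $r$ is $\mathcal G$-invariant, whence $r=0$. Thus $\mathcal L=L^2(Q)$.
\end{proof}

For $x\in\R^2$ and $v\in\Z^2$ put $\varphi(x,v)=\tau(\beta_x(\pi_v)\pi_v^*)$. Then $|\varphi|\le1$ and $K(x,v)=\lim_\omega|\varphi(x_n,v_n)|^2$ on $X\times V$.

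\begin{lemma}\label{uniform}
$|\varphi(x,v)|\to1$ as $x\to0$, uniformly in $v\in\Z^2$.
\end{lemma}

\begin{proof}
We argue by contradiction, in three steps. Let $|\cdot|$ be the supremum norm on $\R^2$.

\emph{Step 1: choice of scales.} For non-amenable $\Gamma\subset SL(2,\Z)$, the pair $(\Z^2\rtimes\Gamma,\Z^2)$ has relative property (T) \cite{Bu}. A $\Gamma$-invariant positive definite function on $\Z^2$ extends to $\Z^2\rtimes\Gamma$, with a $\Gamma$-fixed cyclic vector. So every small enough $0<\varepsilon\le1/8$ has the following property (cf. (1.0) in \cite{NPS}).

\smallskip
(T) Let $\psi$ be a real positive definite function on $\Z^2$ with $\psi(0)=1$, invariant under one of the two projections of $G$. If $(1-\psi)^{1/2}\le\varepsilon$ at the two basis vectors, then $(1-\psi)^{1/2}\le1/8$ everywhere.
\smallskip

Put
\[
D(s,q)=\max\{(1-|\varphi(x,v)|^2)^{1/2}:|x|\le s,\ |v|\le q\}.
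\]
This is non-decreasing in both variables, continuous in $s$, and zero at $s=0$. Suppose the lemma fails. After decreasing $\varepsilon$, the intermediate value theorem gives positive $s_n\to0$ and positive integers $q_n$ with $D(s_n,q_n)=\varepsilon$. Necessarily $q_n\to\infty$. Define $G$-invariant subgroups by
\begin{align*}
X_1&=\{x:\lim_\omega|x_n|/s_n<\infty\},& X_0&=\{x:\lim_\omega|x_n|/s_n=0\},\\
V_1&=\{v:\lim_\omega|v_n|/q_n<\infty\},& V_0&=\{v:\lim_\omega|v_n|/q_n=0\}.
\end{align*}
The maps $x\mapsto\lim_\omega x_n/s_n$ and $v\mapsto\lim_\omega v_n/q_n$ identify $X_1/X_0$ and $V_1/V_0$ equivariantly with $\R^2$. By construction, $\delta$ takes the value $\varepsilon$ somewhere on $X_1\times V_1$.

\emph{Step 2: $\delta$ descends to a continuous function on $\R^2\times\R^2$.} For $v\in V$, let $\psi(v)$ be the mean of $K(\cdot,v)$ over the abelian group $X_0$. If we write $K(\cdot,v)$ as the coefficient of a unit vector, then $\psi(v)$ is the squared norm of the $X_0$-invariant component of that vector. So $\psi$ does not depend on the choice of invariant mean, it is $G$-invariant, and
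\[
K(x,v)\ge2\psi(v)-1\qquad(x\in X_0).
\]
Moreover $\psi$ is positive definite, and $(1-\psi(v))^{1/2}\le\varepsilon$ if $|v_n|\le q_n$ for all $n$. Apply (T) to the function $k\mapsto\psi((q_nk)_n)$ on $\Z^2$. Every element of $V_1$ has the form $(q_nk+v_n)_n$ with $k\in\Z^2$ and $|v_n|\le q_n$. By subadditivity, $(1-\psi)^{1/2}\le1/4$ on $V_1$. Hence $K\ge7/8$ on $X_0\times V_1$, and Lemma \ref{gap} gives $K=1$ there.

In the same way, averaging over $V_0$ and applying (T) on the lattice $\{(s_nk)_n:k\in\Z^2\}\subset X_1$, we get $K=1$ on $X_1\times V_0$.

By \eqref{cocycle}, the class $\bar z(x,v)$ of $z(x,v)$ in $\mathcal U(P_0)/\T$ now depends only on the image of $(x,v)\in X_1\times V_1$ in $\R^2\times\R^2$. The same holds for $\delta$. Next,
\[
\lim_{k\to\infty}\lim_{n\to\omega}D(s_n/k,q_n)=0=\lim_{k\to\infty}\lim_{n\to\omega}D(s_n,q_n/k).
\]
Indeed, suppose the first limit exceeds some $c>0$. Let $k_n$ be the largest $k\le n$ with $D(s_n/k,q_n)>c$. Then $k_n\to\infty$ along $\omega$, and the points where these maxima are attained give an element of $X_0\times V_1$ at which $\delta\ge c$. This is impossible, and the second limit is treated likewise.

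By subadditivity, it follows that on $\R^2\times\R^2$ the function $\delta$ tends to $0$ when either variable does, uniformly for the other in a bounded set. By subadditivity again, $\delta$ is continuous.

\emph{Step 3: $\bar z$ is trivial.} From now on $x,v\in\R^2$. By \eqref{cocycle},
\begin{equation}\label{rule}
\begin{aligned}
\bar z(x',v)=1&\ \Longrightarrow\ \bar z(x+x',v)=\bar z(x,v),\\
\bar z(x,v')=1&\ \Longrightarrow\ \bar z(x,v+v')=\bar z(x,v).
\end{aligned}
\end{equation}
There is no line $E\in\mathbb P^1$ with $\bar z=1$ on $E\times\R^2$. Otherwise the same would hold for some $\gamma E\ne E$, and \eqref{rule} would give $\bar z=1$ everywhere, contrary to Step 1. Similarly, there is no line $F$ with $\bar z=1$ on $\R^2\times F$.

Call a pair of lines $(E,F)$ \emph{null} if $\bar z=1$ on $E\times F$. By \eqref{rule} and the previous paragraph, two different null pairs differ in both entries.

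Null pairs exist. To see this, take distinct elements $(g_k,h_k)\in G$. Both $\|g_k\|$ and $\|h_k\|$ tend to infinity, so there are unit vectors $x_k,v_k$ with $h_kx_k\to0$ and $g_kv_k\to0$. We may assume $x_k\to x$ and $v_k\to v$. For all real $s,r$, continuity and invariance give
\[
\delta(sx,rv)=\lim_k\delta(sx_k,rv_k)=\lim_k\delta(sh_kx_k,rg_kv_k)=0 .
\]
(This is the usual proof of the Mautner phenomenon.) The set of null pairs is $G$-invariant, hence infinite.

Fix a null pair $(E,F)$ and vectors $0\ne x_0\in E$, $v_0\notin F$. Put $\zeta(s,r)=\bar z(sx_0,rv_0)$. Given $\gamma\in G$, choose a null pair $(E',F')$ different from $(E,F)$ and from $(\gamma E,\gamma F)$. There are $v'\in F'$ and real numbers $b_\gamma,c_\gamma$ with
\[
\gamma v_0-v'\in\gamma F,\qquad \gamma x_0-b_\gamma x_0\in E',\qquad v'-c_\gamma v_0\in F .
\]
Apply \eqref{rule} three times, using the null pairs $(\gamma E,\gamma F)$, $(E',F')$ and $(E,F)$ in this order:
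\[
\rho_\gamma(\zeta(s,r))=\bar z(s\gamma x_0,r\gamma v_0)=\bar z(s\gamma x_0,rv')=\bar z(sb_\gamma x_0,rv')=\zeta(b_\gamma s,c_\gamma r).
\]
So $G$ acts on the set of values of $\zeta$ by commuting permutations. The non-amenable group $[G,G]$ therefore fixes each class $\zeta(s,r)$, that is, it preserves the corresponding complex line in $L^2(P_0)$. By Lemma \ref{mixing}, $\zeta=1$. Since $\R^2=\R v_0+F$, we get $\bar z=1$ on $E\times\R^2$, which we have excluded.
\end{proof}

\begin{lemma}\label{slope}
$\cH$ has a slope $L$ such that $Lh=gL$ for all $(g,h)\in\Sigma(\cH)$.
\end{lemma}

\begin{proof}
For $x\in\R^2$, let $\Z^2$ act on $\beta_x(p)L^2(\cB)p$ by $\xi\mapsto\beta_x(\pi_v)\xi\pi_v^*$. The vector $\beta_x(p)p$ has a spectral measure $\nu_x$ on $\R^2/\Z^2$, of mass at most $1$, with $\varphi(x,v)=\int\e(y\wedge v)\,d\nu_x(y)$. By Wiener's lemma, $\sum_y\nu_x(\{y\})^2$ is the mean of $|\varphi(x,\cdot)|^2$. So by Lemma \ref{uniform}, for small $x$ the measure $\nu_x$ has an atom $y(x)$ whose mass tends to $1$ as $x\to0$. Hence
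\begin{equation}\label{linear}
\lim_{x\to0}\ \sup_{v}\|\beta_x(\pi_v)-\e(y(x)\wedge v)\pi_v\|_2=0 .
\end{equation}
Taking for $v$ the basis vectors shows that $y(x)\to0$. Two characters at uniform distance less than $1$ are equal, so \eqref{linear} gives $y(x+x')=y(x)+y(x')$ for small $x,x'$. Therefore $y(x)=Lx$ modulo $\Z^2$ near $0$, for a real matrix $L$.

Let $\gamma=(g,h)\in\Sigma(\cH)$. Apply $\beta_{hx}$ to \eqref{equiv}. Since $\beta_{hx}(w_\gamma)\to w_\gamma$ in $\|\cdot\|_2$, we find that $\|\beta_{hx}(\pi_{gv})-\e(Lx\wedge v)\pi_{gv}\|_2\to0$ uniformly in $v$. Comparison with \eqref{linear} gives $\e(Lhx\wedge gv)=\e(Lx\wedge v)$ for all $v$ and all small $x$. So $Lh=gL$.

Let $b_x$ be the normalized component of $\beta_x(p)p$ in the eigenspace of $y(x)$. Then $\beta_x(\pi_v)b_x=\e(Lx\wedge v)b_x\pi_v$ and $\|b_x-p\|_2\to0$. The element $b_x^*b_x\in L^1(N)$ commutes with $\pi(R_\eta)$, so it equals $p$. Thus $b_x$ is a partial isometry from $p$ onto $\beta_x(p)$. The unitary $W_x\xi=b_x^*\beta_x(\xi)$ on $\cH$ implements $(\beta_{Lx},\beta_x)$, and $W_x\to1$ strongly as $x\to0$.

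Taking products, we get implementing unitaries for all $x\in\R^2$. They are unique up to scalars, so they form a continuous projective representation of $\R^2$. By \cite{Ba}, every such representation lifts to a strongly continuous family with multiplier $\e(\kappa\,x\wedge y/2)$ for some $\kappa$.
\end{proof}

The next two lemmas determine the possible slopes.

\begin{lemma}\label{flat}
Let $\cH$ be an irreducible $R_\eta$--$R_\theta$ bimodule of finite right dimension, with slope $L$. Then $L\ne0$. If $\eta=\theta$ and $L=I$, then $\cH$ is the bimodule of a gauge automorphism $\beta_y$.
\end{lemma}

\begin{proof}
Suppose $L=0$ or $L=I$. For $x\in\Z^2$, $W_x$ is a bimodule map, hence a scalar. So $\kappa=0$, and after multiplication by a character $W$ is a representation of $\R^2/\Z^2$. Let $\cH_0$ be its fixed space. The eigenspaces are the $\cH_0U_k$, $k\in\Z^2$, so $\cH\simeq\cH_0\otimes L^2(R_\theta)$ as a right module. Thus $0<\dim\cH_0<\infty$.

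If $L=0$, the II$_1$ factor $R_\eta$ acts on $\cH_0$, which is impossible. If $L=I$ and $\eta=\theta$, then $\xi\mapsto U_v\xi U_v^*$ is a representation of $\Z^2$ on $\cH_0$. A unit eigenvector $\xi$ satisfies $U_v\xi=\xi\beta_y(U_v)$ for some $y$, and it generates $\cH$ by irreducibility.
\end{proof}

\begin{lemma}\label{arith}
Assume $(*)$, with $\cH$ bifinite, and let $L$ be as in Lemma \ref{slope}. Then $\eta=S\theta$ and $L=C/j(S,\theta)$ for some $(S,C)\in\Delta(\Q)$. If $\cH$ is invertible, one can take $(S,C)\in\Delta(\Z)$.
\end{lemma}

\begin{proof}
Since $L\neq0$ and $\ker L$ is $G$-invariant, $L$ is invertible. If $L'$ also solves the equations $L'h=gL'$, $(g,h)\in G$, then $L^{-1}L'$ commutes with a non-abelian group of $2\times2$ matrices, so it is scalar. The equations have integer coefficients. Hence $L=\lambda C$, with $\lambda$ real and $C$ an integer matrix with coprime entries.

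Let $x\in\Lambda_\theta$, say $\beta_x=\Ad U_k$ on $R_\theta$. The unitary $\xi\mapsto(W_x\xi)U_k$ implements $(\beta_{Lx},\mathrm{id})$. So it belongs to $N$ and induces $\beta_{Lx}$ on $\pi(R_\eta)$. As $[N:\pi(R_\eta)]<\infty$, the normalizer of $\pi(R_\eta)$ in $N$ has finite image in $\Out(R_\eta)$, of order $r$ say. By \eqref{inner}, $rL\Lambda_\theta\subset\Lambda_\eta$. Hence $\lambda(\Q+\theta\Q)=\Q+\eta\Q$. Define $S=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in GL(2,\Q)$ by
\[
\lambda(a\theta+b)=\eta,\qquad\lambda(c\theta+d)=1 .
\]
Then $\eta=S\theta$ and $L=C/j(S,\theta)$.

If $\cH$ is invertible, then $r=1$, and the same argument for $\overline\cH$ gives $L\Lambda_\theta=\Lambda_\eta$. Both groups $\Lambda_\theta,\Lambda_\eta$ are $GL(2,\Z)$-invariant. If $\diag(1,n)$ is the Smith normal form of $C$, we get $\lambda(\Z+\theta\Z)=\Z+\eta\Z=n\lambda(\Z+\theta\Z)$. So $n=1$ and $S,C\in GL(2,\Z)$.

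It remains to compare determinants. Suppose $x\in\theta l+\Z^2$ and $Lx\in\eta l'+\Z^2$, with $l,l'\in\Z^2$. Then $W_x$ is a scalar multiple of $\xi\mapsto U_{l'}\xi U_l^*$. Computing $W_yW_xW_y^*$ in two ways gives
\[
\kappa\,y\wedge x=Ly\wedge l'-y\wedge l\qquad\text{for all }y\in\R^2 .
\]
Take $0\ne k\in\Z^2$ divisible by the denominators of $a,b,c,d$. The two choices $(x,l,l')=((c\theta+d)k,ck,0)$ and $((a\theta+b)k,ak,Ck)$ give
\[
\kappa(c\theta+d)=-c,\qquad\kappa(a\theta+b)=\lambda\det C-a .
\]
Multiplying the second equation by $c\theta+d$ yields $\det C=ad-bc$.
\end{proof}

The last lemma passes from the crossed products to their cores. It follows the approach of \cite{P2} and (8.4 in \cite{IPP}).

\begin{lemma}\label{reduce}
Let $M_1,M_2$ be as in the Theorem. Every non-zero bifinite $M_1$--$M_2$ bimodule $\cE$ contains an irreducible bifinite $R_\eta$--$R_\theta$ bimodule $\cH$. The projections of $\Sigma=\Sigma(\cH)\cap(\Gamma_1\times\Gamma_2)$ to $\Gamma_1$ and $\Gamma_2$ have finite kernels and images of finite index. They are onto if $\cE$ is invertible.
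\end{lemma}

\begin{proof}
We use (Lemma 2 in \cite{P2}): if a separable II$_1$ factor $M$ has property H relative to $B_1$, and $B_2\subset M$ is rigid, then $L^2(M)$ is spanned by $B_2$--$B_1$ bimodules of finite right dimension.

Let $\Theta:M_1\to M_2^t$ be the embedding given by $\cE$. Relative property H passes to amplifications, and rigidity passes to larger ambient algebras (2.4 and Section 4 in \cite{P1}). So the quoted lemma applies to $\Theta(R_\eta),R_\theta^t\subset M_2^t$. It shows that $\cE$ is spanned by $R_\eta$--$R_\theta$ bimodules of finite right dimension. By symmetry, it is also spanned by ones of finite left dimension. Take two non-orthogonal bimodules, one of each kind. The closed image of one under the projection onto the other is bifinite, so it has an irreducible summand $\cH$.

For $(g,h)\in\Gamma_1\times\Gamma_2$, we have $(g,h)\in\Sigma$ iff $u_g\cH u_h^*\simeq\cH$. If $(I,h)\in\Sigma$, then by Frobenius reciprocity the bimodule of $\sigma_h$ occurs in the bifinite bimodule $\overline\cH\otimes_{R_\eta}\cH$. By \eqref{inner}, this happens for only finitely many $h$.

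Non-isomorphic irreducible sub-bimodules are orthogonal. So as $g$ runs over coset representatives for the image of $\Sigma$ in $\Gamma_1$, the sets $u_g\cH M_2$ span mutually orthogonal $R_\eta$--$M_2$ bimodules. These correspond to non-zero projections $q\in\Theta(R_\eta)'\cap M_2^t$. Since $R_\eta'\cap M_1=\mathbb C$, the Pimsner--Popa inequality \cite{PP} gives
\[
\tau(q)1=E_{\Theta(M_1)}(q)\ge[M_2^t:\Theta(M_1)]^{-1}q .
\]
So the number of cosets is at most $[M_2^t:\Theta(M_1)]$. The statements about the second projection follow by symmetry.
\end{proof}

\begin{proof}[Proof of the Theorem]
\emph{Necessity in $3^\circ$.} Let $\cE,\cH,\Sigma$ be as in Lemma \ref{reduce}. The image of $\Sigma$ in $\Gamma_1$ is non-amenable, so it contains a free group of rank two. Lift it to a subgroup $G\subset\Sigma$. Both kernels are finite, so $(*)$ holds. Lemmas \ref{slope} and \ref{arith} give $(S,C)\in\Delta(\Q)$ with $\eta=S\theta$ and $g=ChC^{-1}$ for \emph{all} $(g,h)\in\Sigma$. This proves the condition in $3^\circ$. It also shows that both projections of $\Sigma$ are injective, even when the groups contain $-I$.

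\emph{Part $2^\circ$, and necessity in $1^\circ$.} Let $\cE$ come from an isomorphism $\Theta:M_1\to M_2^t$. Both projections of $\Sigma$ are then onto, so $\Gamma_1=C\Gamma_2C^{-1}$. By injectivity, the bimodules $\cH u_h$, $h\in\Gamma_2$, are pairwise non-isomorphic, hence orthogonal. Their sum is an $R_\eta$--$M_2$ bimodule, and it equals $\cE$ because $\Theta(R_\eta)'\cap M_2^t=\mathbb C$. Thus
\[
\cE\simeq\cH\otimes_{R_\theta}L^2(M_2)\quad\text{as $R_\eta$--$M_2$ bimodules.}
\]
So $\cH$ has right dimension $t$, and $\Theta|_{R_\eta}$ is unitarily conjugate in $M_2^t$ to the embedding $\pi:R_\eta\to R_\theta^t$ given by $\cH$. By symmetry, $\cH$ has left dimension $1/t$. Hence $\cH$ is invertible, and we may take $(S,C)\in\Delta(\Z)$.

The invertible $R_\eta$-bimodule $\cH\otimes_{R_\theta}\overline{\cH(S,C)}$ has slope $I$. By Lemma \ref{flat}, it is the bimodule of some $\beta_y$. So $t=|j(S,\theta)|$, and $\pi$ is unitarily conjugate to $\Phi_{S,C}\circ\beta_y$.

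If $t=1$, the bottom row of $S$ is $(0,\pm1)$. Replacing $(S,C)$ by $(-S,-C)$ does not change the slope, so we may assume it is $(0,1)$. After the inner perturbation, $\Theta(U_v)\in\T U_{C^\sharp v}$. For $(g,h)\in\Sigma$, the unitary $\Theta(u_g)u_h^*$ then induces a gauge automorphism of $R_\theta$. The normalizer of $R_\theta$ in $M_2$ is $\bigcup_{h'\in\Gamma_2}\mathcal U(R_\theta)u_{h'}$. So \eqref{inner} gives $\Theta(u_g)\in\T U_ku_h$ for some $k$.

\emph{Sufficiency in $1^\circ$.} On $\cH(S,C)$, the unitaries implementing $(\sigma_{ChC^{-1}},\sigma_h)$ form a projective representation of
\[
SL(2,\Z)=\langle h_1,h_2\mid h_1^4=1,\ h_2^3=h_1^2\rangle .
\]
Rescaling the unitaries of $h_1$ and then of $h_2$ turns it into a genuine representation. Write it as $\xi\mapsto w_h\sigma_h(\xi)$, so that $w_{hh'}=w_h\sigma_h(w_{h'})$. By \eqref{equiv}, the assignment $u_{ChC^{-1}}\mapsto w_hu_h$, $h\in\Gamma_2$, extends $\Phi_{S,C}$ to a trace preserving isomorphism of $M_1$ onto $M_2^t$.

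\emph{Sufficiency in $3^\circ$.} Write $S=S_1S'S_2$ with $S_1,S_2\in SL(2,\Z)$ and $S'$ diagonal. By $1^\circ$ for the pairs $(S_i,I)$, we may assume $S=S'$. Multiplying $S$ and $C$ by a common rational number, we may assume $S=\diag(\det C,1)$, so $\eta=\theta\det C$. Choose $n\ge1$ with $nC$ integral, and let $\Gamma_0=\Gamma_1\cap C\Gamma_2C^{-1}$. Example 2, for the matrices $nI$ and $nC$, embeds $R_{n^2\eta}$ into $R_\eta$ and into $R_\theta$. Extend these embeddings by $u_g\mapsto u_g$ and by $u_g\mapsto u_{C^{-1}gC}$ respectively. This embeds $M_{n^2\eta}(\Gamma_0)$ with finite index into both $M_1$ and $M_2$.
\end{proof}

\begin{proof}[Proof of Corollary 2]
$1^\circ$. For $S\in GL(2,\Z)$, the equation $S\theta=\theta$ says that $S$ is the matrix of multiplication by $j(S,\theta)$ on $\theta\Z+\Z$. So the formula follows from part $1^\circ$ of the Theorem. If $\theta$ is not quadratic, only $S=\pm I$ occur. If $\theta$ is quadratic, $\mathcal U_\theta$ is the group of positive units of an order in $\Q(\theta)$, which is infinite cyclic by Dirichlet's theorem.

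$2^\circ$. By \eqref{inner}, $(\R^2/\Lambda_\theta)\rtimes SL(2,\Z)$ is a subgroup of $\Out(R_\theta)$. The normalizer of $\Gamma$ in this subgroup is $\mathcal W=(\R^2/\Lambda_\theta)^\Gamma\rtimes\mathcal N(\Gamma)$. For an automorphism of $M$, the Theorem applies with $S=I$ and $\det C=1$. So restriction to the core defines a homomorphism $\Out(M)\to\mathcal W/\Gamma$. Its kernel is represented by the automorphisms that fix $R_\theta$ pointwise. As $R_\theta'\cap M=\mathbb C$, these multiply the $u_g$ by a character of $\Gamma$, and they are outer unless the character is trivial.

Since $g-I$ is invertible over $\Q$ for some $g\in\Gamma$, the fixed points of $\Gamma$ in $\R^2/\Lambda_\theta$ are the classes of $x_1+\theta x_2$ with $x_1,x_2\in F_\Gamma$. To prove surjectivity, note that $\beta_{x_1}$ and $\sigma_C$, $C\in\mathcal N(\Gamma)$, normalize $\sigma(\Gamma)$ and so extend to $M$. For $\beta_{\theta x_2}$, form the larger crossed product in which $U_v$ is defined for all $v\in\Q^2$. There $U_{x_2}u_gU_{x_2}^*\in\T U_{x_2-gx_2}u_g$, so $\Ad U_{x_2}$ preserves $M$ and extends $\beta_{\theta x_2}$.

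Finally, $SL(2,\Z)$ fixes only $0$ in $\Q^2/\Z^2$, and its abelianization is $\Z/12\Z$.
\end{proof}

\noindent{\bf Remarks. 1$^\circ$.} The torsion hypothesis of \cite{P2} cannot be dropped for arbitrary irreducible HT subfactors, even inside $M_\theta(\Gamma)$. If $-I\in\Gamma$, then $R_\theta\rtimes\{\pm I\}$ is also regular, irreducible and HT (3.1 and 5.1 in \cite{P1}). It is not conjugate to $R_\theta$, because $\Gamma/\{\pm I\}$ has trivial center and $\Gamma$ does not. In our proof it is the invertibility of the slope that rules out this ambiguity.

\smallskip
{\bf 2$^\circ$.} Suzuki \cite{S} recently found the first property (T) factors with non-trivial fundamental group, and asked whether such a group can contain an irrational number. Example 3 shows that it can.

Take $\theta=2-\sqrt3$. Then $-1/\theta=\theta-4$, so $R_{-1/\theta}=R_\theta$. View $R=R_\theta\,\overline\otimes\,R_\theta$ as a twisted group algebra of $\Z^4$, with its outer action $\sigma$ of $Sp(4,\Z)$. The group $\Z^4\rtimes Sp(4,\Z)$ has property (T) (Chapter 1 of \cite{BHV}), hence so does its twisted group factor $M=R\rtimes Sp(4,\Z)$ \cite{CJ}. Two copies of Example 3 make $L^2(\R^2)$ an invertible $R$-bimodule of right dimension $\theta^2$. On it the metaplectic operators implement all the pairs $(\sigma_g,\sigma_g)$, with a $\{\pm1\}$-valued multiplier \cite{W}. On $L^2(\R^2)\otimes_RL^2(\R^2)$ the multiplier is trivial. As in the proof of sufficiency in $1^\circ$, we get $\theta^4=97-56\sqrt3\in\mathcal F(M)$.

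\smallskip
{\bf 3$^\circ$.} We do not classify embeddings of infinite index between the factors $M_\theta(\Gamma)$, nor the factors with rational angle. In both situations Lemma \ref{reduce} no longer supplies an irreducible bimodule between the cores, and irreducibility is used in Lemmas \ref{mixing} and \ref{gap}.

\end{document}
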